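\documentclass[10pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath,amsfonts}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\exc}{exc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Bi-Lipschitz embeddings into $L^1$ of metric spaces\\ of Assouad dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

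\begin{document}
\maketitle

\noindent{\small
{\bf Abstract:} We prove that every metric space of Assouad dimension less than $2$ admits a
bi-Lipschitz embedding into $L^1$, with distortion controlled by its covering constants alone.
In particular, every Ahlfors $Q$-regular space with $Q<2$ embeds, whether or not it supports a
Poincar\'e inequality. We also give a compact space of Assouad dimension exactly $2$ that does not
embed. Hence $2$ is the smallest dimension of a doubling metric space that fails to embed into $L^1$.
}

\bigskip

\section{Introduction}

A classical theorem of Assouad~\cite{As} says that a doubling metric space $(X,d)$ has a bi-Lipschitz
copy in a Euclidean space once $d$ is replaced by $d^{\alpha}$ with $0<\alpha<1$. For the metric $d$
itself, the only general statement of this kind concerns very small spaces. If the Assouad dimension of $X$ is less
than $1$, then $X$ is bi-Lipschitz equivalent to an ultrametric space, see~\cite[Chapter~15]{DS}, and so it
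embeds into Hilbert space and into $L^1$.

Above dimension $1$, the differentiation theory of Cheeger~\cite{Che} rules out most targets.
Laakso~\cite{La} constructed Ahlfors $Q$-regular spaces supporting a Poincar\'e inequality for every $Q>1$,
and Cheeger and Kleiner~\cite{CK09} showed that these embed into no Banach space with the Radon--Nikod\'ym
property; see~\cite{CES} for a recent extension of this obstruction. The space $L^1$ lacks that property, and it is
also the target that governs flow-cut gaps in networks~\cite{LLR}. Gupta, Krauthgamer and Lee~\cite{GKL} asked whether every
doubling space embeds into $L^1$. Cheeger and Kleiner~\cite{CK10a} answered this in the negative: the Heisenberg group, which has
dimension $4$, does not embed. On the other hand, they showed in~\cite{CK13} that the Laakso spaces do.
This left open how small a non-embeddable doubling space can be, and in particular whether there are
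such spaces of dimension arbitrarily close to $1$.

In this paper we determine the critical dimension. Our two main results are stated below; the definitions are
in Section~2, and the proofs are in Sections~5 and~6.

\begin{theorema}[Theorem~\ref{thm:embed}]
Every metric space of Assouad dimension less than $2$ admits a bi-Lipschitz embedding into $L^1[0,1]$.
If the space is $(C,s)$-homogeneous with $s<2$, then the distortion is bounded in terms of $C$ and $s$ only.
\end{theorema}

No measure, connectivity or self-similarity is assumed. The theorem applies to all Ahlfors $Q$-regular
spaces with $Q<2$, and to all subsets of Carnot groups of Assouad dimension less than $2$. To our knowledge it is new for every
$s>1$, even among Ahlfors regular spaces that support a Poincar\'e inequality. The hypothesis cannot be relaxed to
include the endpoint.

\begin{theorema}[Theorem~\ref{thm:example}]
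There is a compact metric space of Assouad dimension $2$ that admits no bi-Lipschitz embedding into $L^1$.
\end{theorema}

The earlier result closest to Theorem~A is that of Cheeger and Kleiner~\cite{CK13}. They proved that $X$ embeds into $L^1$
if it carries a \emph{Lipschitz light} function, that is, a Lipschitz function $u\colon X\to\R$ such that the preimage of each
interval of length $r$ breaks up, at scale $r$, into pieces of diameter at most a constant times $r$. This criterion covers a large class of inverse
limits of graphs, and it has since been verified for other classes, such as certain self-similar sets~\cite{Da} and
quasiconformal trees~\cite{FG}. For series-parallel graphs an embedding was obtained earlier in~\cite{GNRS}. Each of these
results uses a particular structure of the space. A bound on the dimension gives much less. It implies that \emph{most} level sets of a Lipschitz function
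break up at a given place and scale, but exceptional level sets may occur at every scale.

Our embedding is a random function $F\colon X\to\R$, built one scale at a time. Locally, $F$ is a combination of finitely many $1$-Lipschitz
functions, which we call potentials, with nonnegative random weights of mean one. This gives the upper Lipschitz bound.
To separate points, we add a tent-shaped function of one potential, with a random sign, on a small piece of a thickened level set.
This step is a form of the construction in~\cite{CK13}, and it preserves the mean of the weights. The new part of the argument
produces such a small piece at a prescribed point without increasing the Lipschitz constants of the potentials.
We arrange the potentials in a finite tree, in which each one is a slight tilt of its parent. A packing argument shows that one of the tilts can always be
\emph{replaced}, near the given level set, by a distance function. The replacement creates steep slopes. We confine these to regions
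where all the potentials involved are affine functions of a single one, and there the slopes can be absorbed into the weights.

Theorem~B is included to show that Theorem~A is sharp, and its method is known. The idea of repeatedly doubling pieces of the plane is due to Lee and
Sidiropoulos~\cite{LS}. The use of cuts that are monotone along lines comes from~\cite{CK10b,LR}. We place the doubled pieces at sparse scales, so that the dimension is exactly
$2$, and give a short direct proof.

The paper is organized in the following way. Section~2 fixes the terminology and reduces Theorem~A to finite spaces.
Section~3 contains two counting lemmas, which are the only places where the hypothesis $s<2$ is used, and introduces the tree of potentials.
In Section~4 we carry out the modification in a single ball, see Proposition~\ref{prop:local}. In Section~5 we iterate it over all scales and prove
Theorem~A. The last section contains the proof of Theorem~B and some remarks.

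\section{Notation and definitions}

Throughout, $(X,d)$ is a metric space, and $B(z,R)$ is the \emph{closed} ball with center $z$ and radius $R$. A set is
\emph{$r$-separated} if any two of its points are at distance at least $r$. An \emph{$r$-chain} is a finite sequence of points in which
consecutive points are at distance at most $r$; a single point counts as a chain. We write $t^+=\max\{t,0\}$. A partition \emph{splits} a set
if the set is not contained in one member of the partition. Members of a partition may be empty.

\begin{definition}
Let $C\ge1$ and $s>0$. We say that $X$ is \emph{$(C,s)$-homogeneous} if, whenever $0<r\le R$, every $r$-separated subset of a ball of radius $R$ has at most
$C(R/r)^s$ points. The \emph{Assouad dimension} of $X$ is the infimum of all $s$ for which this holds with some $C$.
\end{definition}

This property passes to subsets and is unchanged when the metric is multiplied by a constant. It implies that $X$ is separable.
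An Ahlfors $Q$-regular space is $(C,Q)$-homogeneous for some $C$.

A map $f$ from $X$ into a normed space has \emph{distortion at most $D$} if there is $c>0$ with
\[
c\,d(x,y)\le\|f(x)-f(y)\|\le Dc\,d(x,y)\quad\text{for all }x,y\in X.
\]
The following reduction is standard.

\begin{lemma}\label{lem:finite}
Let $X$ be separable. If every finite subset of $X$ embeds with distortion at most $D$ into some space $L^1(\mu)$, then $X$ embeds with distortion at most $D$ into $L^1[0,1]$.
\end{lemma}

\begin{proof}
Exhaust a countable dense subset of $X$ by finite sets. Normalize their embeddings so that $c=1$ and a fixed base point is sent to $0$. The ultralimit of these maps
extends to an embedding of $X$, with distortion at most $D$, into an ultraproduct of $L^1$ spaces. Such an ultraproduct is isometric to an $L^1$ space~\cite{He},
and every separable subspace of an $L^1$ space embeds isometrically into $L^1[0,1]$.
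\end{proof}

In Sections~3--5 we fix $C\ge1$ and $0<s<2$. Unless stated otherwise, $X$ is then a \emph{finite} $(C,s)$-homogeneous space.
All constants depend only on $C$, $s$ and the parameters that are explicitly mentioned.

\section{Level sets of Lipschitz functions in dimension less than two}

In this section we fix a point $z\in X$ and work at unit scale. For a function $u$ on $X$ with $u(z)=0$ and for $t>0$, let
\[
V(u,t):=\big\{p\in X:\ \text{some $t$-chain contained in } B(z,1)\cap\{|u|\le t\}\text{ joins $z$ to $p$}\big\}.
\]
The next two lemmas rest on the same count, which is familiar from the slicing theorems of Marstrand~\cite{Ma}: about $1/r$ well separated chains,
each with about $1/r$ points, do not fit into a ball. The first lemma concerns parallel level sets.

\begin{lemma}\label{lem:slab}
For each $t\in(0,1]$ there is $\ell\in(0,t/16]$ with the following property. For every $1$-Lipschitz function $v\colon X\to\R$ there is
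$b\in[t/4,t/2]$ such that no $\ell$-chain contained in $\{|v-b|\le\ell\}$ starts in $B(z,1)$ and ends outside $B(z,2)$.
\end{lemma}

\begin{proof}
There are at least $t/(12\ell)$ numbers $b_j=t/4+3j\ell$ in $[t/4,t/2]$, with $j=0,1,\dots$. Suppose that each of them admits such a chain.
Along the chain, the distance to $z$ takes a value in $(1+2k\ell,\,1+(2k+1)\ell]$ for every integer $k\ge0$ with $(2k+1)\ell\le1$.
So the chain contains at least $1/(4\ell)$ points of $B(z,2)$ that are $\ell$-separated. Points on chains with different $j$ are also at distance at least $\ell$,
because their values of $v$ differ by at least $\ell$. Therefore
\[
\frac{t}{48\,\ell^{2}}\le C\Big(\frac2\ell\Big)^{s}.
\]
Since $s<2$, this fails if $\ell$ is small enough.
\end{proof}

The second lemma concerns level sets through the fixed point $z$.

\begin{lemma}\label{lem:tilt}
For all $\eps,\delta\in(0,1]$ there are $t\in(0,\eps]$ and a finite set $\Theta\subset[-\eps,\eps]$, with $0\in\Theta=-\Theta$, that have the following property.
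If $u,\psi\colon X\to\R$ are $1$-Lipschitz and vanish at $z$, then there is $\theta\in\Theta$ such that
\[
|\psi|\le\delta\quad\text{on }V(u+\theta\psi,t).
\]
\end{lemma}

\begin{proof}
Let $t\le\min\{\eps,\delta/8\}$ and $\Theta=[-\eps,\eps]\cap(8t/\delta)\Z$. Then $\#\Theta\ge\eps\delta/(8t)$. Suppose that the conclusion fails for all $\theta\in\Theta$.
For each $\theta$ there is then a $t$-chain in $B(z,1)\cap\{|u+\theta\psi|\le t\}$ along which $|\psi|$ goes from $0$ to a value greater than $\delta$.
As in the previous proof, this chain contains a $t$-separated set $S_\theta$ of at least $\delta/(8t)$ points at which $|\psi|>\delta/2$.

Let $p\in S_\theta$ and $p'\in S_{\theta'}$ with $\theta\ne\theta'$. Then
\[
|(u+\theta'\psi)(p)|\ge|\theta-\theta'|\,|\psi(p)|-t>3t,\qquad |(u+\theta'\psi)(p')|\le t.
\]
Since $u+\theta'\psi$ is $2$-Lipschitz, we get $d(p,p')>t$. Hence $\eps\delta^2/(64t^2)\le Ct^{-s}$, which fails if $t$ is small enough.
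\end{proof}

We now choose the parameters of the construction. Let $J$ be the least integer greater than $8^sC$, and let $t_0=1/8$.
Suppose that $0\le i<J$ and that $t_i$ has been chosen. Let $\ell_i$ be given by Lemma~\ref{lem:slab} with $t=t_i$, and put
\[
h_i:=\frac{\ell_i}{10J},\qquad \eps_{i+1}:=\frac{h_i}{8}.
\]
Let $t_{i+1}$ and $\Theta_{i+1}$ be given by Lemma~\ref{lem:tilt} with $\eps=\eps_{i+1}$ and $\delta=t_i/16$. These choices depend only on $C$ and $s$, and they satisfy
\begin{equation}\label{eq:param}
t_{i+1}\le\eps_{i+1}\le \frac{t_i}{1000},\qquad \sum_{j=i+1}^J\eps_j\le \frac{h_i}{4}<1 .
\end{equation}

A \emph{word} of length $|\beta|=j$, where $0\le j\le J$, is an element $\beta\in\Theta_1\times\dots\times\Theta_j$. The empty word is denoted by $\emptyset$, and
$\beta\theta$ is the word $\beta$ followed by the letter $\theta$. Words of length $J$ are \emph{leaves}, and all other words are \emph{internal}. We denote the set of leaves by
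$\Lambda$, and put $n:=\#\Lambda$. We write $\one\in\R^\Lambda$ for the vector with all entries equal to $1$.

\begin{definition}
A \emph{frame} is a family $\Psi=(\psi_\beta)$ of $1$-Lipschitz functions on $X$, indexed by the internal words. Its \emph{potentials} are defined by
\begin{equation}\label{eq:pot}
u_\emptyset:=0,\qquad u_{\beta\theta}:=u_\beta+\theta\psi_\beta .
\end{equation}
For $w\in\R^\Lambda$ we set
\[
\Psi[w]:=\frac1n\sum_{\lambda\in\Lambda}w_\lambda u_\lambda .
\]
\end{definition}

By~\eqref{eq:param}, all potentials of a frame are $1$-Lipschitz. We will also use formula~\eqref{eq:pot} to define the potentials of families of functions that are not $1$-Lipschitz.

\begin{lemma}\label{lem:free}
Let $\Psi$ be a frame with $\psi_\beta(z)=0$ for all internal $\beta$. Then there is an internal word $\alpha$ such that
\[
\psi_\alpha\ge-\tfrac14\quad\text{on }V(u_\alpha,t_{|\alpha|}).
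\]
\end{lemma}

\begin{proof}
Starting from $\beta_0=\emptyset$, use Lemma~\ref{lem:tilt} to choose words $\beta_{i+1}=\beta_i\theta$ such that the sets $V_i:=V(u_{\beta_i},t_i)$ satisfy
\[
|\psi_{\beta_i}|\le t_i/16\le\tfrac18\quad\text{on }V_{i+1},\qquad 0\le i<J.
\]
On $B(z,1)$ we have $|u_{\beta_i}-u_{\beta_{i+1}}|\le\eps_{i+1}$. Since $t_{i+1}+\eps_{i+1}\le t_i$, it follows that $V_{i+1}\subset V_i$.

If none of $\beta_0,\dots,\beta_{J-1}$ has the required property, there are points $y_i\in V_i$ with $\psi_{\beta_i}(y_i)<-1/4$.
For $j>i$ we have $y_j\in V_{i+1}$, so $\psi_{\beta_i}(y_j)\ge-1/8$ and $d(y_i,y_j)\ge1/8$. Thus $B(z,1)$ contains a $\tfrac18$-separated set of $J$ points,
contrary to the choice of $J$.
\end{proof}

\section{Modification of a frame in a ball}

The goal of this section is the following proposition. It provides a perturbation of $\Psi[w]$ that contains a random sign $\xi$ near a given point, and
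after which the function is piecewise of the same form as before.

\begin{proposition}\label{prop:local}
There are constants $A\ge1$ and $a\in(0,1]$, depending only on $C$ and $s$, such that the following holds. Given a frame $\Psi$, a point $z\in X$ and $R>0$,
one can choose at random
\begin{itemize}
\item functions $g$ and $f_\lambda$, $\lambda\in\Lambda$, on $X$, and a leaf $\lambda_0$,
\item a partition $\mathcal Q$ of $X$ with a distinguished member $Q_0\supset X\setminus B(z,2R)$,
\item for each $Q\in\mathcal Q$, a frame $\Psi_Q$ and two $\Lambda\times\Lambda$ matrices $M_Q^{1}$, $M_Q^{-1}$ with nonnegative entries,
\end{itemize}
so that {\rm(i)--(iii)} hold for every outcome, and {\rm(iv)} holds as well.
\begin{enumerate}
\item[\rm(i)] The functions $g$ and $f_\lambda$ vanish on $Q_0$, are $A$-Lipschitz, and are bounded in absolute value by $AR$.
\item[\rm(ii)] We have $g\ge aR$ on $B(z,aR)$.
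\item[\rm(iii)] For each $Q\in\mathcal Q$ we have $\frac12(M_Q^{1}+M_Q^{-1})\one=\one$. For all $w\in\R^\Lambda$ and $\xi\in\{-1,1\}$, the function
\[
\Psi[w]+\frac1n\sum_{\lambda\in\Lambda}w_\lambda f_\lambda+\frac{\xi}{n}\,w_{\lambda_0}g-\Psi_Q[M_Q^\xi w]
\]
is constant on $Q$.
\item[\rm(iv)] Each set $S\subset X$ is split by $\mathcal Q$ with probability at most $A\diam(S)/R$.
\end{enumerate}
\end{proposition}

\begin{proof}
We replace $d$ by $d/R$ and $\psi_\beta$ by $(\psi_\beta-\psi_\beta(z))/R$. Thus we may assume that $R=1$ and that all $\psi_\beta$ vanish at $z$.
Let $\alpha$ be given by Lemma~\ref{lem:free}, let $i=|\alpha|$, and write
\[
t=t_i,\qquad \ell=\ell_i,\qquad h=h_i,\qquad t'=t_{i+1},\qquad v=|u_\alpha|,\qquad V=V(u_\alpha,t).
\]
Let $b\in[t/4,t/2]$ be given by Lemma~\ref{lem:slab} for $v$, and put $\rho:=|v-b|$. Let $\Om$ be the set of endpoints of all $\ell$-chains in $\{\rho\le\ell\}$ that start in $B(z,1)$.
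Then $\Om\subset B(z,2)$. Put $\Om_0:=\Om\cap\{\rho\le\ell/2\}$.

The random input consists of three independent, uniformly distributed numbers
\[
\kappa\in[1/8,1/4],\qquad \omega\in[0,h],\qquad \omega'\in[0,t'/8].
\]

\medskip
\noindent\emph{Step 1: insertion of a cone and truncation.}
Let $\phi:=\kappa-d(\cdot,z)$, and define
\[
\widetilde\psi_\alpha:=\begin{cases}\max\{\psi_\alpha,\phi\}&\text{on }V\cap\{v<b\},\\ \psi_\alpha&\text{elsewhere,}\end{cases}
\qquad\qquad \widetilde\psi_\beta:=\psi_\beta\quad\text{for }\beta\ne\alpha .
\]
Denote the potentials of this family by $\widetilde u_\beta$. On $V\setminus B(z,1/2)$ we have $\phi<-1/4\le\psi_\alpha$, by the choice of $\alpha$. Hence
\begin{equation}\label{eq:supp}
\widetilde\psi_\alpha=\psi_\alpha\quad\text{outside }U:=V\cap\{v<b\}\cap B(z,1/2).
\end{equation}

The function $\widetilde\psi_\alpha$ may jump across the level $v=b$, and we remove the jump by truncation. Let $\mathcal S$ be the set of internal words that begin with $\alpha$, including $\alpha$ itself.
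For $\beta\in\mathcal S$, put $m(\beta):=|\beta|-i$ and
\[
\sigma_\beta:=\big|\,|\widetilde u_\beta|-b\,\big|-(3m(\beta)+1)h-\omega,\qquad T_\beta:=\frac2h\,\sigma_\beta^+ .
\]
For $\beta\in\mathcal S$, define
\[
\psi'_\beta:=\begin{cases}\max\{-T_\beta,\min\{\widetilde\psi_\beta,T_\beta\}\}&\text{on }\Om,\\ \widetilde\psi_\beta&\text{elsewhere.}\end{cases}
\]
For internal $\beta\notin\mathcal S$, let $\psi'_\beta:=\psi_\beta$. Denote the potentials of this family by $u'_\beta$, and set
\[
f_\lambda:=u'_\lambda-u_\lambda,\qquad\lambda\in\Lambda.
\]

On $\Om$ we have $|\widetilde\psi_\beta|\le2$ for all internal $\beta$. So~\eqref{eq:param} gives $|\widetilde u_\beta-u_\alpha|\le h/2$ on $\Om$ for $\beta\in\mathcal S$, and therefore
\begin{equation}\label{eq:sigma}
\big|\sigma_\beta-\big(\rho-(3m(\beta)+1)h-\omega\big)\big|\le h/2,\qquad |\widetilde u_\beta|\ge b-\ell-h/2>h\qquad\text{on }\Om .
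\end{equation}
We record three consequences, for $p\in\Om$ and $\beta\in\mathcal S$.
\begin{enumerate}
\item[(a)] If $\rho(p)\le h/2$, then $\sigma_\beta(p)\le0$, and so $\psi_\beta'(p)=0$.
\item[(b)] If $\sigma_\beta(p)\ge h$, then $T_\beta(p)\ge2$, and so $\psi'_\beta(p)=\widetilde\psi_\beta(p)$.
\item[(c)] If $\sigma_\beta(p)<h$, then $p\in\Om_0$, and $\sigma_\gamma(p)<0$ for all $\gamma\in\mathcal S$ with $|\gamma|>|\beta|$.
\end{enumerate}
For (c), note that~\eqref{eq:sigma} gives $\rho(p)<(3m(\beta)+\frac52)h+\omega\le4Jh\le\ell/2$. A second use of~\eqref{eq:sigma}, with $m(\gamma)\ge m(\beta)+1$, then gives $\sigma_\gamma(p)<-h$.

\medskip
\noindent\emph{Step 2: Lipschitz bounds.}
Let $S\subset X$ with $\diam S\le h/4$. We claim that one of the following alternatives holds for all values of $\kappa$ and $\omega$ simultaneously.
\begin{enumerate}
\item[(I)] $S\subset\Om\cap\{\rho\le h/2\}$.
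\item[(II)] Either $\widetilde\psi_\alpha=\psi_\alpha$ on all of $S$, or $\widetilde\psi_\alpha=\max\{\psi_\alpha,\phi\}$ on all of $S$. In addition, either $S\subset\Om$ or $S\cap\Om_0=\emptyset$.
\end{enumerate}
If $S$ meets $\Om_0$, then $\rho\le\ell$ on $S$, and each point of $S$ is reached from $\Om$ by one more step of length at most $\ell$. So $S\subset\Om$, and the last assertion of (II) always holds.
If $S$ misses $U$, then (II) holds by~\eqref{eq:supp}. Suppose that $S$ meets $U$. Then $S\subset B(z,1)$ and $v\le b+h/4\le t$ on $S$, so $S\subset V$.
If $v<b$ on all of $S$, then (II) holds. Otherwise $S$ contains points with $v<b$ and points with $v\ge b$. Then $\rho\le h/4$ on $S$, and as $S\subset B(z,1)$, we obtain (I). This proves the claim.

In case (I) we have $\psi'_\beta=0$ on $S$ for $\beta\in\mathcal S$, by (a). In case (II) all $\widetilde\psi_\beta$, and hence all $\widetilde u_\beta$, are $1$-Lipschitz on $S$.
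If $S\subset\Om$, the defining formula shows that $\psi'_\beta$ is $(2/h)$-Lipschitz on $S$. If $S\cap\Om_0=\emptyset$, then $\psi_\beta'=\widetilde\psi_\beta$ on $S$, by (b) and (c).
In all cases $\psi'_\beta$ is $(2/h)$-Lipschitz on $S$.

The difference $\psi'_\beta-\psi_\beta$ vanishes outside $B(z,2)$ and is bounded by $4$. It is therefore $(32/h)$-Lipschitz on $X$.
By~\eqref{eq:param}, each $f_\lambda$ is also $(32/h)$-Lipschitz and bounded by $4$.

\medskip
\noindent\emph{Step 3: new frames and weights.}
For each $p\in X$ we give every internal word $\beta$ one of the following labels.
\begin{itemize}
\item \emph{Zero}, if $\beta\in\mathcal S$, $p\in\Om$ and $\sigma_\beta(p)\le0$.
\item \emph{Steep}, if $\beta\in\mathcal S$, $p\in\Om$ and $0<T_\beta(p)<|\widetilde\psi_\beta(p)|$. This label also records the signs of the three nonzero numbers
$\widetilde\psi_\beta(p)$, $\widetilde u_\beta(p)$ and $|\widetilde u_\beta(p)|-b$.
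\item \emph{Cone}, if neither of the above applies, $\beta=\alpha$ and $\widetilde\psi_\alpha(p)>\psi_\alpha(p)$.
\item \emph{Old}, in all remaining cases.
\end{itemize}
Let $\mathcal Q'$ be the partition of $X$ according to the complete list of labels. Let $Q_0$ be the member on which all labels are old. It contains $X\setminus B(z,2)$, and all $f_\lambda$ vanish on it.

Fix a nonempty $Q\in\mathcal Q'$, and define the frame $\Psi_Q=(\psi_\beta^Q)$ by
\[
\psi^Q_\beta:=\begin{cases}\psi_\beta&\text{if $\beta$ is labelled old,}\\ -d(\cdot,z)&\text{if $\beta$ is labelled cone,}\\ 0&\text{if $\beta$ is labelled zero or steep.}\end{cases}
\]
Denote its potentials by $u_\beta^Q$. If $\beta$ is not steep, then $\psi'_\beta-\psi^Q_\beta$ is constant on $Q$. Hence $u'_\mu-u_\mu^Q$ is constant on $Q$ for every leaf $\mu$ that has no steep prefix.

Now suppose that $\beta$ is steep. Then $0<\sigma_\beta<h$ on $Q$. By (c), all longer words in $\mathcal S$ are labelled zero. Again by (c), all shorter words $\gamma\in\mathcal S$ have $\sigma_\gamma\ge h$ on $Q$,
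and so they are labelled old or cone. In particular, a leaf has at most one steep prefix, and $u'_\beta=\widetilde u_\beta=u^Q_\beta+\text{const}$ on $Q$. The three recorded signs are fixed on $Q$, so
\[
\psi'_\beta=q_\beta\,u_\beta^Q+\text{const}\quad\text{on }Q,\qquad\text{where }q_\beta\in\{-2/h,\,2/h\}.
\]
Let $\Lambda_\beta$ be the set of leaves that begin with $\beta$. For $\mu\in\Lambda_\beta$, let $\theta(\mu)$ be the letter of $\mu$ that follows $\beta$. Then
\begin{equation}\label{eq:steep}
u^Q_\mu=u^Q_\beta,\qquad u'_\mu=\big(1+q_\beta\theta(\mu)\big)u^Q_\beta+\text{const}\quad\text{on }Q .
\end{equation}

Define the matrix $M_Q$ as follows. If $\lambda$ has no steep prefix, then $(M_Qw)_\lambda:=w_\lambda$. If $\lambda$ has the steep prefix $\beta$, then
\[
(M_Qw)_\lambda:=\frac1{\#\Lambda_\beta}\sum_{\mu\in\Lambda_\beta}\big(1+q_\beta\theta(\mu)\big)w_\mu .
\]
The entries are nonnegative, because $|q_\beta\theta(\mu)|\le(2/h)\eps_{i+1}=1/4$. The sets $\Theta_j$ are symmetric, so $\theta(\mu)$ has mean zero over $\Lambda_\beta$, and hence $M_Q\one=\one$.
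By~\eqref{eq:steep},
\begin{equation}\label{eq:rep}
\Psi[w]+\frac1n\sum_\lambda w_\lambda f_\lambda=\frac1n\sum_\lambda w_\lambda u'_\lambda=\Psi_Q[M_Qw]+\text{const}\quad\text{on }Q .
\end{equation}

\medskip
\noindent\emph{Step 4: the probability that $\mathcal Q'$ splits a set.}
Let $r:=\diam S\le h/4$. In case (I) of Step~2, all points of $S$ have the same labels. Consider case (II).
At a point where $\beta$ is steep, both $|\widetilde u_\beta|$ and $\big||\widetilde u_\beta|-b\big|$ exceed $h$, by~\eqref{eq:sigma} and the definition of $\sigma_\beta$.
So the last two recorded signs agree at all points of $S$ where $\beta$ is steep. If $S\cap\Om_0=\emptyset$, then by (c) the labels zero and steep do not occur on $S$.
It follows that $S$ can be split only if $0$ lies between the minimum and the maximum over $S$ of one of the functions
\[
\phi-\psi_\alpha,\qquad \sigma_\beta,\qquad \sigma_\beta-\tfrac h2\widetilde\psi_\beta,\qquad\sigma_\beta+\tfrac h2\widetilde\psi_\beta\qquad(\beta\in\mathcal S).
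\]
Each of these has oscillation at most $2r$ on $S$. The first is $\kappa$ plus a nonrandom function. For fixed $\kappa$, each of the others is $-\omega$ plus a function that does not depend on $\omega$.
Thus $\mathcal Q'$ splits $S$ with probability at most $16r+6r\,\#\mathcal S/h$.

\medskip
\noindent\emph{Step 5: the tent.}
On $B(z,t/8)$ we have $v\le t/8<b-\ell$. So this ball misses $\Om$ and is contained in $V\cap\{v<b\}$. On it we also have $\phi-\psi_\alpha\ge1/8-t/4>0$.
Therefore $B(z,t/8)$ lies in the member $Q_*\in\mathcal Q'$ on which $\alpha$ is labelled cone and all other words are labelled old. The matrix $M_{Q_*}$ is the identity.

Apply Lemma~\ref{lem:tilt} with $u=u_\alpha$ and $\psi=-d(\cdot,z)$. We obtain $\theta\in\Theta_{i+1}$ such that
\[
\widehat u:=u_\alpha-\theta\,d(\cdot,z)\qquad\text{satisfies}\qquad W:=V(\widehat u,t')\subset B(z,t/16)\subset Q_* .
\]
Let $\lambda_0$ be the leaf obtained from $\alpha\theta$ by appending zeros. Then $u^{Q_*}_{\lambda_0}=\widehat u$, and in particular $\widehat u$ is $1$-Lipschitz. Define
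\[
g:=\big(t'/4-|\widehat u-\omega'|\big)^+\ \text{ on }W,\qquad g:=0\ \text{ on }X\setminus W .
\]
Then $g$ vanishes outside $W_0:=W\cap\{|\widehat u|\le3t'/8\}$, and every point within distance $t'/2$ of $W_0$ belongs to $W$. Since $0\le g\le t'/4$, it follows that $g$ is $1$-Lipschitz on $X$.
On $B(z,t'/16)\subset W$ we have $|\widehat u-\omega'|\le3t'/16$, and so $g\ge t'/16$. This gives (ii) with $a=t_J/16$. Together with Step~2, it also gives (i).

Let $\mathcal Q$ be obtained from $\mathcal Q'$ by dividing $Q_*$ into the three sets
\[
Q_*^{1}:=\{g>0,\ \widehat u<\omega'\},\qquad Q_*^{-1}:=\{g>0,\ \widehat u\ge\omega'\},\qquad Q_*\cap\{g=0\}.
\]
All three are given the frame $\Psi_{Q_*}$. For $e\in\{-1,1\}$ we have $g=e\,\widehat u+\text{const}$ on $Q_*^e$. For $Q=Q_*^e$, let $M_Q^\xi$ be the diagonal matrix that multiplies the coordinate
$\lambda_0$ by $1+e\xi$ and leaves the other coordinates unchanged. On every other member of $\mathcal Q$ we have $g=0$, and there we let both matrices be the one defined in Step~3.
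Now (iii) follows from~\eqref{eq:rep}.

Finally, let $r=\diam S\le\min\{h/4,t'/2\}$. The last subdivision can split $S$ only if $S$ meets $W_0$. In that case $S\subset W$, and one of the three numbers $\omega'-t'/4$, $\omega'$, $\omega'+t'/4$ must lie
between the minimum and the maximum of $\widehat u$ over $S$. This has probability at most $24r/t'$. With Step~4, this proves (iv) for such sets. For sets of larger diameter, (iv) is trivial once $A$ is large enough.
\end{proof}

\section{Construction of the embedding}

We now apply Proposition~\ref{prop:local} along a geometric sequence of scales. The use of randomly placed boundaries, which a given small ball is unlikely to meet, is borrowed from the theory of padded
partitions, see for instance~\cite{GKL}. Let $A$, $a$ and $n$ be as above. Put $\chi:=\lceil C(8/a)^s\rceil$, and fix an integer $\nu$ such that
\begin{equation}\label{eq:K}
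K:=2^\nu\ge 32A\chi n/a .
\end{equation}

\begin{proposition}\label{prop:global}
Let $R_0>0$, let $k_1\in\N$, and put $R_k:=K^{-k}R_0$. There is a random function $F\colon X\to\R$ such that
\begin{equation}\label{eq:upper}
\E|F(x)-F(y)|\le 11A\,d(x,y)\quad\text{for all }x,y\in X,
\end{equation}
and such that
\begin{equation}\label{eq:lower}
\E|F(x)-F(y)|\ge\frac{a}{32\chi n}\,d(x,y)
\end{equation}
whenever $4R_k\le d(x,y)<8R_k$ for some $0\le k<k_1$.
\end{proposition}

\begin{proof}
For each $k$, fix a maximal $aR_k$-separated subset of $X$. A ball of radius $8R_k$ contains at most $\chi$ of its points. So we can color it with $\chi$ colors in such a way that
points of the same color are at distance greater than $8R_k$. Let $Z_k$ be a color class chosen uniformly at random, independently for each $k$. For each $x\in X$, the set $Z_k$ meets $B(x,aR_k)$ with probability at least $1/\chi$.

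For $0\le k\le k_1$ we construct a random function $F_k$ and a random partition $\mathcal P_k$ of $X$, together with a frame $\Psi_P$ and a vector $w_P\in[0,\infty)^\Lambda$ for each $P\in\mathcal P_k$.
We start from $F_0=0$ and $\mathcal P_0=\{X\}$, with the zero frame and the vector $\one$.

Step $k$, for $0\le k<k_1$, is as follows. Call $z\in Z_k$ \emph{active} if $B(z,3R_k)$ is contained in a single member $P(z)$ of $\mathcal P_k$. For each active $z$, apply Proposition~\ref{prop:local} to $\Psi_{P(z)}$, $z$ and $R_k$,
and choose a uniformly random sign $\xi_z$. All these random inputs are independent of each other and of the previous ones. Denote the resulting objects by $f^z_\lambda$, $g^z$, $\lambda_0(z)$, $\mathcal Q^z$ and $Q_0^z$, and set
\[
F_{k+1}:=F_k+\Delta_k,\qquad
\Delta_k:=\frac1n\sum_{z\text{ active}}\Big(\sum_{\lambda\in\Lambda}(w_{P(z)})_\lambda\,f^z_\lambda+\xi_z\,(w_{P(z)})_{\lambda_0(z)}\,g^z\Big).
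\]
For each active $z$, every $Q\in\mathcal Q^z$ other than $Q_0^z$ is contained in $B(z,2R_k)\subset P(z)$. We remove $Q$ from $P(z)$ and make it a member of $\mathcal P_{k+1}$, with the frame $\Psi_Q$ and the vector $M_Q^{\xi_z}w_{P(z)}$.
What remains of a set $P\in\mathcal P_k$ is also a member of $\mathcal P_{k+1}$, and it keeps the frame and the vector of $P$. The balls $B(z,2R_k)$, $z\in Z_k$, are disjoint, so these operations do not interfere with each other.
The frames that occur consist of the zero function and the functions $-d(\cdot,p)$ with $p\in X$. There are thus only finitely many of them, and no question of measurability arises.

Let $\mathcal G$ be the $\sigma$-algebra generated by all random inputs \emph{except the signs}. The partitions, the frames, the active points, the leaves $\lambda_0(z)$, the functions $f^z_\lambda$ and $g^z$, and the matrices $M_Q^{\pm1}$
are $\mathcal G$-measurable, since none of them depends on the vectors $w_P$. Given $\mathcal G$, the vectors $w_P$ with $P\in\mathcal P_k$ depend only on the signs chosen before step $k$.
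By induction and Proposition~\ref{prop:local}(iii), for all $P\in\mathcal P_k$,
\begin{equation}\label{eq:inv}
F_k-\Psi_P[w_P]\ \text{ is constant on }P,\qquad \E[w_P\mid\mathcal G]=\one .
\end{equation}
The weights are nonnegative and the potentials are $1$-Lipschitz. Hence
\begin{equation}\label{eq:same}
\E\big[\,|F_k(x)-F_k(y)|\ \big|\ \mathcal G\big]\le d(x,y)\quad\text{if $x$ and $y$ lie in the same member of }\mathcal P_k .
\end{equation}
A set of diameter at most $R_k$ meets at most one of the balls $B(z,2R_k)$, $z\in Z_k$. So~\eqref{eq:inv} and Proposition~\ref{prop:local}(i) give
\begin{align}
\E\big[\,|\Delta_k(x)|\ \big|\ \mathcal G\big]&\le2AR_k&&\text{for all }x\in X,\label{eq:size}\\
\E\big[\,|\Delta_k(x)-\Delta_k(y)|\ \big|\ \mathcal G\big]&\le2A\,d(x,y)&&\text{if }d(x,y)\le R_k.\label{eq:lip}
\end{align}
We set $F:=F_{k_1}$.

\medskip
\noindent\emph{Proof of~\eqref{eq:upper}.}
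Let $D:=d(x,y)>0$, and let $m\le k_1$ be the number of steps $k$ with $R_k\ge D$. Let $j\le m$ be the largest index for which $x$ and $y$ lie in the same member of $\mathcal P_j$. This index is $\mathcal G$-measurable.
By~\eqref{eq:same}, the function $F_j$ contributes at most $D$ to $\E[|F(x)-F(y)|\mid\mathcal G]$. If $j<m$, then $\Delta_j$ contributes at most $2AD$, by~\eqref{eq:lip}.

If $j<k<m$, then $\Delta_k(x)=\Delta_k(y)=0$. Indeed, if $B(z,2R_k)$ contains one of the two points, then $B(z,3R_k)$ contains both, and so $z$ is not active.
By~\eqref{eq:size}, the steps $k\ge m$ contribute at most $4A\sum_{m\le k<k_1}R_k\le8AD$. Adding these bounds gives~\eqref{eq:upper}.

\medskip
\noindent\emph{Proof of~\eqref{eq:lower}.}
Write $R:=R_k$ and $S:=B(x,4R)$. For $j<k$ we have $\diam S\le8R\le R_j$, so $S$ meets at most one of the balls $B(z,2R_j)$, $z\in Z_j$.
Condition on the earlier steps, and suppose that $\mathcal P_j$ does not split $S$. By Proposition~\ref{prop:local}(iv), the partition $\mathcal P_{j+1}$ then splits $S$ with probability at most $8AR/R_j$.
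Thus $\mathcal P_k$ splits $S$ with probability at most $16A/K\le1/2$.

The set $Z_k$ is independent of $\mathcal P_k$. So with probability at least $1/(2\chi)$, the set $S$ is not split by $\mathcal P_k$ and there is a point $z\in Z_k\cap B(x,aR)$. This event belongs to $\mathcal G$; suppose that it occurs.
Then $B(z,3R)\subset S$, so $z$ is active. We have $g^z(x)\ge aR$, and $g^z(y)=0$ because $d(y,z)\ge3R$. Therefore
\[
F_{k+1}(x)-F_{k+1}(y)=Y+\xi_z\,\frac1n(w_{P(z)})_{\lambda_0(z)}\,g^z(x),
\]
where, given $\mathcal G$, the sign $\xi_z$ is independent of the pair $(Y,w_{P(z)})$. Averaging over $\xi_z$ and using~\eqref{eq:inv}, we see that the conditional expectation of $|F_{k+1}(x)-F_{k+1}(y)|$ is at least $aR/n$.
By~\eqref{eq:size}, the later steps change $\E|F(x)-F(y)|$ by at most $8AR/K$. In view of~\eqref{eq:K},
\[
\E|F(x)-F(y)|\ge\frac{aR}{2\chi n}-\frac{8AR}{K}\ge\frac{aR}{4\chi n}\ge\frac{a}{32\chi n}\,d(x,y).\qedhere
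\]
\end{proof}

\begin{theorem}\label{thm:embed}
For all $C\ge1$ and $0<s<2$ there is $D=D(C,s)$ such that every $(C,s)$-homogeneous metric space embeds into $L^1[0,1]$ with distortion at most $D$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:finite}, we may assume that $X$ is finite. Choose $N\in\N$ with $2^N\ge\diam X$. For $j=0,\dots,\nu-1$, let $F^j$ be given by Proposition~\ref{prop:global} with $R_0=2^{N+j}$.
If $k_1$ is large enough, then every pair of distinct points of $X$ satisfies~\eqref{eq:lower} for at least one $j$. The map $x\mapsto(F^0(x),\dots,F^{\nu-1}(x))$ takes values in the $\ell^1$-sum of $\nu$ spaces $L^1(\mathbb P)$,
which is an $L^1$ space. Its distortion is at most $352\,\nu A\chi n/a$.
\end{proof}

\section{Failure of embeddability in dimension two}

In this section $|\cdot|$ is the Euclidean norm on $\R^2$, balls in $\R^2$ are Euclidean, and $\mathbb D$ is the closed unit disc. A \emph{triple} is a sequence $\tau=(x,y,x')$ of points of $\mathbb D$ such that $y$ lies on the segment $[x,x']$.
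For a map $F$ from $\mathbb D$ into a normed space, the \emph{excess} of $F$ on $\tau$ is
\[
\exc_\tau(F):=\|F(x)-F(y)\|+\|F(y)-F(x')\|-\|F(x)-F(x')\|\ge0 .
\]

\subsection{Pairs of maps with the same boundary values}

\begin{lemma}\label{lem:disc}
For each integer $N\ge3$ there is a finite set $\mathcal C$ of triples with the following property. If $F,G\colon\mathbb D\to L^1[0,1]$ are $1$-Lipschitz and agree on $\partial\mathbb D$, then
\[
\|F(0)-G(0)\|\le\frac{12}N+\sum_{\tau\in\mathcal C}\big(\exc_\tau(F)+\exc_\tau(G)\big).
\]
\end{lemma}

\begin{proof}
Let $p_j:=(\cos(\pi j/N),\sin(\pi j/N))$ for $j\in\Z/2N\Z$. Let $q_j=(q_j^1,q_j^2)$ be the midpoint of $[p_{j+1},p_{j+N}]$. Then $|q_j|=\sin(\pi/(2N))\le\delta:=2/N$.
Let $H$ be the set of the four points $(\pm\delta,\pm\delta)$, which lie in $\mathbb D$. Let $\mathcal C$ consist of the triples
\[
(p_j,0,p_{j+N}),\qquad(p_{j+1},q_j,p_{j+N}),\qquad\big((q_j^1,-\delta),q_j,(q_j^1,\delta)\big),\qquad\big((-\delta,e\delta),(q_j^1,e\delta),(\delta,e\delta)\big),
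\]
where $j\in\Z/2N\Z$ and $e=\pm1$. Since $4\sqrt2\,\delta\le12/N$, it suffices to prove that
\begin{equation}\label{eq:cut}
\|F(0)-G(0)\|\le\sum_{x\in H}\|F(x)-F(0)\|+\sum_{\tau\in\mathcal C}\big(\exc_\tau(F)+\exc_\tau(G)\big).
\end{equation}
This inequality is linear in finitely many distances. By integration over $[0,1]$, and by the identity $|c-c'|=\int_\R|\one_{\{c>r\}}-\one_{\{c'>r\}}|\,dr$, it is enough to prove it for maps $F,G$ with values in $\{0,1\}$ that agree on $\partial\mathbb D$.

For such maps the right-hand side of~\eqref{eq:cut} is a nonnegative integer. Suppose that it is zero and that $F(0)\neq G(0)$, say $F(0)=1$ and $G(0)=0$.
Vanishing excess means that if the two ends of a triple have the same value, then so does its middle point. Since $F=1$ on $H$, the last two kinds of triples give $F(q_j)=1$ for all $j$.
The first kind, applied to both $F$ and $G$, gives $F(p_j)\ne F(p_{j+N})$ for all $j$. So there is $j$ with $F(p_j)=1$ and $F(p_{j+1})=0$. Then $F(p_{j+N})=0$, and the second kind of triple gives $F(q_j)=0$, a contradiction.
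\end{proof}

\subsection{The example}

We choose radii $r_k$ and finite sets $E_k\subset[0,1]^2$ for $k\ge1$ by induction, starting from $r_0=1$. A \emph{circle of level $k$} is a circle of radius $r_k$ centered at a point of $E_k$.
Let $E_k$ be the set of points of $4r_k\Z^2\cap[0,1]^2$ at distance at least $3r_k$ from all circles of lower levels. As $r_k\to0$ with the lower levels fixed, this condition discards $O(1/r_k)$ lattice points.
So we can choose $r_k\le2^{-k}r_{k-1}$ such that $\#E_k\ge r_k^{-2}/32$.

Put $b_k(x):=(r_k-\dist(x,E_k))^+$. For $\omega\in\{0,1\}^\N$ define
\[
\iota_\omega\colon[-2,3]^2\to\R^2\times\ell^\infty,\qquad \iota_\omega(x):=\big(x,(\omega_kb_k(x))_{k\ge1}\big),
\]
where $\R^2\times\ell^\infty$ carries the maximum of the two norms. Each $\iota_\omega$ is an isometric embedding. Let $X_2$ be the union of their images.

\begin{theorem}\label{thm:example}
The space $X_2$ is compact and has Assouad dimension $2$. It admits no bi-Lipschitz embedding into $L^1[0,1]$.
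\end{theorem}

\begin{proof}
The map $(x,\omega)\mapsto\iota_\omega(x)$ is continuous, so $X_2$ is compact. Since $X_2$ contains a square, its dimension is at least $2$.

For the upper bound, let $0<r\le R$, and consider the points $\iota_\omega(x)$ in the ball of radius $R$ centered at $\iota_{\omega^0}(x_0)$. They satisfy $x\in B(x_0,R)$.
Circles of levels $j<k$ are at distance at least $2r_k$ from each other. So among the indices $k$ with $r_k\ge4R$, there is at most one for which a circle of level $k$ meets $B(x_0,3R)$.
For each of the others, either $b_k=0$ on $B(x_0,R)$, or $b_k\ge2R$ there. In the first case $\omega_k$ does not affect the point, and in the second case $\omega_k=\omega^0_k$.
Changing the coordinates $\omega_k$ with $r_k\le r$ moves a point by at most $r$. Hence the ball lies in the $r$-neighborhood of $2^{m+1}$ sets of the form $\iota_\omega(B(x_0,R)\cap[-2,3]^2)$, where $m=\#\{k:r<r_k<4R\}$.
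Since $r_k/r_{k-1}\to0$, we have $2^m\le C_\eps(R/r)^\eps$ for each $\eps>0$. Thus the Assouad dimension is at most $2$.

Now suppose that $f\colon X_2\to L^1[0,1]$ is $1$-Lipschitz and that $\|f(p)-f(q)\|\ge c\,d(p,q)$ for all $p,q\in X_2$, with $c>0$. Fix $N\ge3$, and let $\mathcal C$ be given by Lemma~\ref{lem:disc}.
For $p\in[-1,2]^2$ put
\[
F_{k,p,\omega}(x):=r_k^{-1}f\big(\iota_\omega(p+r_kx)\big)\quad(x\in\mathbb D),\qquad \Phi_k(p,\omega):=\sum_{\tau\in\mathcal C}\exc_\tau(F_{k,p,\omega}).
\]
We use Kirchheim's theorem~\cite{Ki}: if $\varphi$ is a Lipschitz map from an open subset of $\R^2$ into a metric space, then for almost every $p$ there is a seminorm $\|\cdot\|_p$ on $\R^2$ such that
\[
d(\varphi(p+x),\varphi(p+y))=\|x-y\|_p+o(|x|+|y|).
\]
A seminorm is additive along segments. So for each $\omega$ we have $\Phi_k(p,\omega)\to0$ as $k\to\infty$, for almost every $p$.
Equip $\{0,1\}^\N$ with the uniform product measure. The functions $\Phi_k$ are uniformly bounded, and hence
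\[
I_k:=\int\!\!\int_{[-1,2]^2}\Phi_k(p,\omega)\,dp\,d\omega\to0 .
\]

The function $\Phi_k(\cdot,\omega)$ is Lipschitz with constant $6\,\#\mathcal C/r_k$. For $0<\eta<1$, the discs $B(p,\eta r_k)$, $p\in E_k$, are disjoint and have total area at least $\pi\eta^2/32$. Therefore
\[
\frac1{\#E_k}\sum_{p\in E_k}\int\Phi_k(p,\omega)\,d\omega\le6\eta\,\#\mathcal C+\frac{32}{\pi\eta^2}\,I_k ,
\]
and so the left-hand side tends to $0$ as $k\to\infty$. Changing the $k$-th coordinate of $\omega$ preserves the product measure. Consequently there are $k$, a point $p\in E_k$, and sequences $\omega,\omega'$ that differ exactly in the $k$-th coordinate, such that
$\Phi_k(p,\omega)+\Phi_k(p,\omega')\le1/N$.

The maps $F=F_{k,p,\omega}$ and $G=F_{k,p,\omega'}$ are $1$-Lipschitz. They agree on $\partial\mathbb D$, because $b_k$ vanishes on the circles of level $k$. Since $d(\iota_\omega(p),\iota_{\omega'}(p))=r_k$, Lemma~\ref{lem:disc} gives
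\[
c\le\|F(0)-G(0)\|\le 13/N .
\]
As $N$ was arbitrary, this is a contradiction.
\end{proof}

\subsection{Concluding remarks}

Theorems~\ref{thm:embed} and~\ref{thm:example} show that an upper bound $s$ on the Assouad dimension forces embeddability into $L^1$ exactly when $s<2$. We end with comments on the other hypotheses.

\begin{remark}
The target in Theorem~\ref{thm:embed} cannot be replaced by $\ell^1$, by a Hilbert space, or by any other Banach space with the Radon--Nikod\'ym property.
By~\cite{CK09}, the spaces of Laakso~\cite{La} with $1<Q<2$ embed into none of these.
\end{remark}

\begin{remark}
Assouad dimension cannot be replaced by Hausdorff dimension. By Lemma~\ref{lem:finite}, the space $X_2$ has finite subsets $S_j$ whose least distortion into $L^1$ tends to infinity.
The set $\{0\}\cup\bigcup_j\{2^{-j}\}\times2^{-j}S_j$ in $\R\times\R^2\times\ell^\infty$ is countable and compact, and it does not embed into $L^1$.
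\end{remark}

\begin{remark}
We have not tried to optimize the constant $D(C,s)$, and we do not know its true order of growth as $s\to2$. The space $X_2$ is not Ahlfors $2$-regular, since it is not $(C,2)$-homogeneous for any $C$.
Our arguments do not decide whether every $(C,2)$-homogeneous space embeds into $L^1$.
\end{remark}

\end{document}
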